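\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{Global convergence of classical DFP under the Wolfe conditions\\
for uniformly convex objectives with Lipschitz Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the unmodified Davidon--Fletcher--Powell (DFP) method converges
on every uniformly convex objective with a Lipschitz continuous Hessian. The
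dimension, the positive definite initial matrix, the Wolfe constants, and the
accepted weak Wolfe steps are arbitrary. A recent counterexample of Liu, Wang,
Wen, Zhang, and Yuan shows that continuity of the Hessian would not suffice.
Our theorem covers the closed convex Broyden class, and so removes the
restriction on the Broyden parameter in the 1987 theory of Byrd, Nocedal, and
Yuan for these objectives. The Hessian approximations and their inverses stay
bounded. Convergence is R-linear, and it is Q-superlinear with the usual
unit-step-first rule. DFP reduces the gradient by a factor $\epsilon$ within
$O(\tr B_0-\log\det B_0+\log(1/\epsilon))$ iterations, and the linear
dependence on $\tr B_0$ is optimal. The proof maintains a factorization of the
Hessian approximation whose columns are rebuilt on separate time scales. We
also show that smoothness cannot replace uniform convexity. On an explicit
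strictly convex quartic polynomial in two variables, DFP with strong Wolfe
steps can converge to a nonstationary point, however small the curvature
constant is.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Can the Davidon--Fletcher--Powell (DFP) method with a Wolfe line search fail on
a smooth, uniformly convex function? The method is the original quasi-Newton
algorithm \cite{Davidon1991,FletcherPowell1963}. Powell proved its global
convergence with exact line search, first for uniformly convex objectives
\cite{Powell1971} and then for convex ones \cite{Powell1972}. He later treated
the Broyden--Fletcher--Goldfarb--Shanno (BFGS) method with a Wolfe line search
\cite{Powell1976}. Byrd, Nocedal, and Yuan extended that theorem to the convex
Broyden class, provided that the Broyden parameter stays away from the DFP
value \cite{ByrdNocedalYuan1987}. The missing endpoint became one of the
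best-known open problems in the field \cite{Nocedal1992,Fletcher1994}.

The positive results for DFP with inexact steps are conditional. Some assume a
property of the generated sequence, such as finite length or monotone gradient
norms \cite{Yuan1995}. Others restrict the line search as well or instead
\cite{Xu1997,Pu2002}. The local theory starts from good approximations to the
minimizer and its Hessian \cite{BroydenDennisMore1973}. In 2026, Liu, Wang,
Wen, Zhang, and Yuan constructed a uniformly convex function of class $C^2$ on
which DFP with strong Wolfe steps does not converge \cite{LiuEtAl2026}. Their
function is a quadratic plus infinitely many bumps of shrinking width, and its
Hessian is not Lipschitz continuous. They asked whether smoother examples
exist. This left the problem open under the customary smoothness assumption of
quasi-Newton theory, and in particular for objectives of class $C^3$.

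This paper shows that there is no such example. Theorem~\ref{thm:main} proves
that DFP converges whenever the objective is uniformly convex and its Hessian
is Lipschitz continuous on the initial level set. Nothing is assumed about the
iterates or the matrices, and the step lengths need only satisfy the two weak
Wolfe inequalities. The theorem also gives bounded matrices, a global iteration
bound, and superlinear convergence. Theorem~\ref{thm:convex} then examines
objectives that are only convex. The function values still converge to the
minimum if the Hessian is positive definite and locally Lipschitz away from the
minimizers. One nonoptimal point with a singular Hessian can destroy
convergence, even for a strictly convex quartic. Thus Powell's theorem for BFGS
on convex functions has no analogue for DFP, at any level of smoothness.

The main difficulty is to bound the Hessian approximation $B_k$. A trace
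weighted by the current inverse Hessian can grow by a factor
$1+O(\norm{s_k})$ in the step $s_k$. The line search controls only
$\sum_k\norm{s_k}^2$, so the iterates might travel an infinite distance close
to one level surface. We must therefore show that the first-order changes
cancel along paths of any length. To do so, we write $B_k$ as a multiple of
$g_kg_k^T$ plus $n-1$ rank-one terms. We rebuild each term only after the method
has done an amount of work proportional to its size. Between rebuilds the term
hardly changes, and convexity confines the iterates to a region that it
determines. The error incurred during this period is then bounded by the size
of the term, regardless of the distance traveled.

Section~\ref{sec:statement} states the results, and Section~\ref{sec:overview}
formulates the trace estimate on which the positive results rest.
Section~\ref{sec:factorization} constructs the factorization and proves that
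estimate. Section~\ref{sec:convergence} derives convergence and the rates. The
quartic example is in Section~\ref{sec:quartic}. Section~\ref{sec:relation}
compares the results with earlier work, and Section~\ref{sec:conclusion}
concludes. Appendix~\ref{app:rotation} proves a matrix lemma.

\section{The DFP question for smooth objectives and its answer}
\label{sec:statement}

Let $n\ge2$, $g_k=\nabla f(x_k)$, $B_0\succ0$, and $H_k=B_k^{-1}$. The convex
Broyden class is the iteration
\begin{gather}
s_k=-\alpha_kH_kg_k,\qquad x_{k+1}=x_k+s_k,\qquad y_k=g_{k+1}-g_k,\notag\\
B_{k+1}=B_k-\frac{B_ks_ks_k^TB_k}{s_k^TB_ks_k}+\frac{y_ky_k^T}{s_k^Ty_k}
+\phi_k(s_k^TB_ks_k)\,\zeta_k\zeta_k^T,\qquad
\zeta_k=\frac{y_k}{s_k^Ty_k}-\frac{B_ks_k}{s_k^TB_ks_k},
\label{eq:broyden}
\end{gather}
with $\phi_k\in[0,1]$. Classical DFP is the case $\phi_k\equiv1$, and BFGS is
the case $\phi_k\equiv0$. Fix $0<c_1<c_2<1$. The step lengths $\alpha_k>0$
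satisfy the weak Wolfe conditions
\begin{equation}\label{eq:wolfe}
f(x_{k+1})\le f(x_k)+c_1g_k^Ts_k,\qquad g_{k+1}^Ts_k\ge c_2g_k^Ts_k .
\end{equation}
The strong Wolfe conditions also require
$|g_{k+1}^Ts_k|\le c_2|g_k^Ts_k|$. By \eqref{eq:wolfe}, $s_k^Ty_k>0$ and
$B_{k+1}\succ0$. We assume that $g_k\ne0$ for all $k$, since otherwise the
method stops at a minimizer of the convex objective. Norms are Euclidean or
spectral unless they carry a subscript. We measure matrices by the function of
Byrd and Nocedal \cite{ByrdNocedal1989},
\[
\psi(B)=\tr B-\log\det B .
\]
It satisfies $\psi(B)\ge n$, $\tr B\le2\psi(B)$, and
$\norm{B^{-1}}\le e^{\psi(B)}$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $f\in C^2(\R^n)$ be convex. Suppose that, for some $m>0$,
\[
mI\preceq\nabla^2f(x)\preceq MI,\qquad
\norm{\nabla^2f(x)-\nabla^2f(x')}\le L\norm{x-x'}
\]
on the level set $\{f\le f(x_0)\}$, and let $x_*$ be the minimizer. Take any
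$B_0\succ0$, any $\phi_k\in[0,1]$, and any step lengths satisfying
\eqref{eq:wolfe}. Put $\vartheta_0=\max\{c_2,1-2c_1\}<1$.
\begin{enumerate}
\item[(i)] The iterates converge to $x_*$, and
$\sup_k\psi(B_k)\le C\psi(B_0)$.
\item[(ii)] We have $\limsup_k\norm{x_k-x_*}^{1/k}\le\vartheta_0$.
\item[(iii)] If $c_1<1/2$, the unit step satisfies the strong Wolfe conditions
for all large $k$. If $\alpha_k\to1$, the convergence is Q-superlinear.
\item[(iv)] For classical DFP and every $\vartheta\in(\vartheta_0,1)$,
\[
\norm{g_k}\le\vartheta^{\,k-C_\vartheta\psi(B_0)}\norm{g_0}\qquad(k\ge0).
\]
\end{enumerate}
The constant $C$ depends only on $n,m,M,L,c_1,c_2$, and $f(x_0)-f(x_*)$. The
constant $C_\vartheta$ depends on these and on $\vartheta$.
\end{theorem}

In particular, a Wolfe search with $c_1<1/2$ that tries $\alpha=1$ first makes
DFP globally and superlinearly convergent. By \cite{LiuEtAl2026}, the Lipschitz
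condition cannot be replaced by continuity. The next theorem shows how far the
curvature assumption can be relaxed.

\begin{theorem}[Convex objectives]\label{thm:convex}
\leavevmode
\begin{enumerate}
\item[(a)] Let $f\in C^2(\R^n)$ be convex, with $\{f\le f(x_0)\}$ bounded.
Suppose that $\nabla^2f$ is positive definite and Lipschitz continuous near
every point of this set that is not a minimizer. Then $f(x_k)\to\min f$ for
all $B_0\succ0$, all $\phi_k\in[0,1]$, and all steps satisfying
\eqref{eq:wolfe}.
\item[(b)] The polynomial
\begin{equation}\label{eq:quartic}
f(u,v)=v+v^2+uv^2+(u^2+v^2)^2
\end{equation}
has bounded level sets, and its Hessian is positive definite except at the
origin. For all $0<c_1<1/2$ and $c_1<c_2<1$, there are $x_0$, $B_0\succ0$, and
strong Wolfe steps for which the classical DFP iterates converge to the origin,
where $\nabla f=(0,1)^T$.
\end{enumerate}
\end{theorem}

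\section{Overview of the proof}
\label{sec:overview}

\subsection{One update}

We drop the index $k$, mark the next iterate by $+$, and set
\[
\delta=g^THg,\qquad q=-g^Ts=\alpha\delta,\qquad \tau=\frac{s^Ty}{q},\qquad
a=\frac\alpha\tau=\frac{s^TBs}{s^Ty},
\]
\[
u=\frac{g+y/\tau}{\sqrt\delta},\qquad v=\frac{y}{\sqrt{s^Ty}},\qquad
\gamma=u^THu,\qquad \varsigma=(1-\tau)\sqrt a .
\]
The vector $g+y/\tau$ is the secant prediction of the gradient at the minimizer
on the search line. For $\tau=\phi=1$, formula \eqref{eq:update} below gives
the trace identity used by Powell \cite{Powell1971}.

\begin{proposition}[Update identities]\label{prop:update}
The update \eqref{eq:broyden} satisfies
\begin{gather}
B_+=B-\frac{gg^T}{\delta}+\phi uu^T+vv^T,\label{eq:update}\\
\frac{\det B_+}{\det B}=\frac{1+\phi\gamma}{a},\qquad
\frac{\delta_+}{\delta}=\frac{\gamma}{1+\phi\gamma}+(1-\tau)^2a,
\label{eq:det-delta}\\
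\phi uu^T+vv^T=\frac{\phi\,g_+g_+^T}{\delta(1+\phi\varsigma^2)}+zz^T,\qquad
z=\sqrt{1+\phi\varsigma^2}\;v
+\frac{\phi\varsigma}{\sqrt{1+\phi\varsigma^2}}\frac{g_+}{\sqrt\delta}.
\label{eq:z}
\end{gather}
\end{proposition}

\begin{proof}
Since $Bs=-\alpha g$, we have $s^TBs=\alpha q$ and $\zeta=(g+y/\tau)/q$. This
gives \eqref{eq:update}. The definitions give $u=g/\sqrt\delta+\sqrt a\,v$ and
$u=g_+/\sqrt\delta+\varsigma v$. Substituting the second relation and
completing the square proves \eqref{eq:z}.

Next, $y^THg=-\tau\delta$, so $u^THg=0$. After a linear change of coordinates,
$B=I$, $g/\sqrt\delta=\mathbf e_1$, and $u=\sqrt\gamma\,\mathbf e_2$. Then
$B_+=FF^T$, where $F$ has the columns
$v=(\sqrt\gamma\,\mathbf e_2-\mathbf e_1)/\sqrt a$,
$\sqrt{1+\phi\gamma}\,\mathbf e_2$, $\mathbf e_3,\dots,\mathbf e_n$. Computing
$(\det F)^2$ and $\norm{F^{-1}(u-\varsigma v)}^2$ proves \eqref{eq:det-delta}.
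\end{proof}

\subsection{The trace estimate}

Write $g(x)=\nabla f(x)$ and $A(x)=\nabla^2f(x)$. Let $\Lambda\ge1$. We call a
set $K$ \emph{regular}, with constant $\Lambda$, if for all $x,x'\in K$ and
$d=x'-x$,
\begin{equation}\label{eq:regular}
\begin{gathered}
\norm d\le\Lambda,\qquad \Lambda^{-1}\le\norm{g(x)}\le\Lambda,\qquad
\Lambda^{-1}I\preceq A(x)\preceq\Lambda I,\\
\norm{A(x')-A(x)}\le\Lambda\norm d,\qquad
\norm{g(x')-g(x)-A(x)d}\le\Lambda\norm d^2,\\
\Lambda^{-1}\norm d^2\le f(x')-f(x)-g(x)^Td\le\Lambda\norm d^2 .
\end{gathered}
\end{equation}
In our applications, $K$ is the shell between two level surfaces. A $C^1$
function $h$ is a \emph{test function} if, for the same $x,x'$,
\[
|h(x)|,\norm{\nabla h(x)}\le\Lambda,\quad
\norm{\nabla h(x')-\nabla h(x)}\le\Lambda\norm d,\quad
|h(x')-h(x)-\nabla h(x)^Td|\le\Lambda\norm d^2 .
\]
Until Section~\ref{sec:bounded}, the constants in $\lesssim$, $\asymp$, and
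$O(\cdot)$ depend only on $n,\Lambda,c_1,c_2$.

Suppose that $x_k,x_{k+1}\in K$. The first Wolfe inequality gives
$(1-c_1)q_k\ge\Lambda^{-1}\norm{s_k}^2$ and
$c_1q_k\le f(x_k)-f(x_{k+1})\le q_k$. The second gives
$(1-c_2)q_k\le s_k^Ty_k\le2\Lambda\norm{s_k}^2$. Together with
$\norm{g_k}^2\le\norm{B_k}\delta_k$, these show that
\begin{equation}\label{eq:scales}
\begin{gathered}
q_k\asymp s_k^Ty_k\asymp\norm{s_k}^2\asymp f(x_k)-f(x_{k+1}),\qquad
\tau_k\asymp1,\qquad \norm{v_k}\lesssim1,\\
\delta_k^{-1}\lesssim\tr B_k,\qquad
a_k\lesssim\{f(x_k)-f(x_{k+1})\}\tr B_k .
\end{gathered}
\end{equation}

\begin{proposition}[Trace estimate]\label{prop:trace}
Let the iterates $x_0,\dots,x_N$ lie in a regular set, and put
\[
T=\max_{0\le k\le N}\tr B_k,\qquad \E=N+T\{f(x_0)-f(x_N)\}.
\]
Then, for every test function $h$,
\[
T\lesssim\tr B_0+\E,\qquad
\left|\sum_{k=0}^{N-1}\frac{h(x_{k+1})-h(x_k)}{\tau_k\delta_k}\right|
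\lesssim\tr B_0+\E .
\]
\end{proposition}

The length of the path does not appear in these bounds. If the decrease of $f$
is small, the first bound and the determinant formula limit both $T$ and $N$.
The method therefore cannot stall above the minimum. The second bound gives the
finer control of $B_k$ needed near the minimizer.

The proof tracks the following quantities for $j=1,\dots,n-1$.
\begin{center}
\small
\begin{tabular}{@{}lll@{}}
\toprule
quantity & meaning & role\\
\midrule
$\xi_j$ & column of a factor of $B_k-g_kg_k^T/\delta_k$ & orthogonal to $s_k$\\
$b_j$ & last time at which $\xi_j$ was rebuilt & reference time\\
$\sigma_j$ & length of $\xi_j$ modulo the gradient at time $b_j$
 & rebuilding costs $O(\sigma_j^2)$\\
$w_j$ & upper bound for $\norm{\xi_j}/\sigma_j$ at time $b_j$
 & iterates move by $O(1/w_j)$\\
\bottomrule
\end{tabular}
\end{center}

\section{Construction of a slowly varying factorization}
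\label{sec:factorization}

Throughout this section, the hypotheses of Proposition~\ref{prop:trace} hold.

\subsection{Geometry of a regular set}

For $x\in K$, with $A=A(x)$ and $g=g(x)$, define
\[
\nu(x)=\frac{A^{-1}g}{g^TA^{-1}g},\qquad
S(x)=A^{-1}-\frac{A^{-1}gg^TA^{-1}}{g^TA^{-1}g},\qquad
p(x)=h(x)\nu(x)+S(x)\nabla h(x),
\]
where $h$ is a test function. These maps are bounded and Lipschitz continuous
on $K$. The matrix $S(x)$ is positive semidefinite with kernel $\R g$, and
$g^Tp(x)=h(x)$. Set
\[
\ip\eta\xi_x=\eta^TS(x)\xi,\qquad |\xi|_x=\ip\xi\xi_x^{1/2},\qquad
r(x,x')=\bigl(\norm{x'-x}^2+|f(x')-f(x)|\bigr)^{1/2}.
\]
The function $r$ is a bounded metric on $K$. Every vector splits as
\begin{equation}\label{eq:split}
\xi=(\nu(x)^T\xi)\,g(x)+\xi^\circ,\qquad
\norm{\xi^\circ}^2\asymp(\xi^\circ)^TA^{-1}\xi^\circ=|\xi|_x^2 .
\end{equation}

\begin{lemma}[Change of base point]\label{lem:geometry}
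Let $x,x'\in K$, $d=x'-x$, and $r=r(x,x')$. For all $\xi,\eta\in\R^n$,
\begin{align}
|\xi|_{x'}&\lesssim|\xi|_x+r\norm\xi,\label{eq:g1}\\
|\xi^Td|+|\xi^T(p(x')-p(x))|&\lesssim r|\xi|_x+r^2\norm\xi,\label{eq:g2}\\
|\ip\eta\xi_{x'}-\ip\eta\xi_x|
&\lesssim\norm\eta\,|\xi^Td|+\norm\xi\,(r|\eta|_x+r^2\norm\eta),
\label{eq:g3}\\
r^2\norm\xi&\lesssim|\xi^Td|+r|\xi|_x+\norm\xi\max\{f(x')-f(x),0\}.
\label{eq:g4}
\end{align}
\end{lemma}

\begin{proof}
Primes denote values at $x'$. By \eqref{eq:regular}, both $g^Td$ and $g'^Td$
are $O(r^2)$, and $g=g'-A'd+O(r^2)$. Also $S'A'd=d-(g'^Td)\nu'$, and
$d^TA'\nu'$ is a bounded multiple of $g'^Td$. Hence
\[
S'g=-d+O(r^2),\qquad
g^Tp'=h(x')-\nabla h(x')^Td+O(r^2)=g^Tp+O(r^2).
\]
We also have $|g|_{x'}=|g-g'|_{x'}\lesssim r$. Splitting $\xi$ by
\eqref{eq:split} now proves \eqref{eq:g1} and \eqref{eq:g2}. Splitting $\eta$
gives
\[
\ip\eta\xi_{x'}-\ip\eta\xi_x
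=(\nu^T\eta)\,\xi^TS'g+(\eta^\circ)^T(S'-S)\xi,
\]
which proves \eqref{eq:g3}. Finally, the lower bound in the last line of
\eqref{eq:regular} gives $r^2\lesssim|g^Td|+\max\{f(x')-f(x),0\}$. Multiply by
$|\nu^T\xi|$, and use $(\nu^T\xi)g^Td=\xi^Td-(\xi^\circ)^Td$ and
$\norm\xi\lesssim|\nu^T\xi|+|\xi|_x$. Since $r\lesssim1$, this proves
\eqref{eq:g4}.
\end{proof}

For $w\ge1$, define the norm $\norm\xi_{x,w}=|\xi|_x+\norm\xi/w$. Estimates
\eqref{eq:g1} and \eqref{eq:g2} imply
\begin{equation}\label{eq:g5}
\norm\xi_{x',w}\lesssim(1+rw)\norm\xi_{x,w},\qquad
|\xi^Td|+|\xi^T(p(x')-p(x))|\lesssim r(1+rw)\norm\xi_{x,w}.
\end{equation}

\subsection{The columns and their schedule}

Let $0<\eps\le1/2$ be a small number, to be fixed in terms of
$n,\Lambda,c_1,c_2$. Until Section~\ref{sec:trace-proof}, all implied constants
are independent of $\eps$. Define the \emph{work} of step $k$ by
\[
e_k=1+T\{f(x_k)-f(x_{k+1})\},\qquad\text{so that}\quad
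\sum_{k<N}e_k=\E,\qquad 1+a_k+T\norm{s_k}^2\lesssim e_k .
\]

We construct vectors $\xi_1(k),\dots,\xi_{n-1}(k)$ by induction on $k$. Column
$j$ carries a birth time $b_j\le k$, a size $\sigma_j$, and a weight $w_j$.
These three labels change only when the column is rebuilt. We maintain the
following properties.
\begin{enumerate}
\item[(F1)] $B_k=g_kg_k^T/\delta_k+\sum_{j<n}\xi_j(k)\xi_j(k)^T$.
\item[(F2)] We have $b_1\le\dots\le b_{n-1}$ and
$\sigma_1\ge\dots\ge\sigma_{n-1}>0$. With $w_0=1$ and $b=b_j$,
\[
\sigma_j=|\xi_j(b)|_{x_b},\qquad
w_j=\max\{w_{j-1},\norm{\xi_j(b)}/\sigma_j\},\qquad
\ip{\xi_j(b)}{\xi_l(b)}_{x_b}=0\quad(l<j).
\]
\end{enumerate}
Since $B_k-g_kg_k^T/\delta_k$ annihilates $s_k$, property (F1) gives
\begin{equation}\label{eq:orthogonal}
\xi_j(k)^Ts_k=0,\qquad \norm{\xi_j(k)}^2\le T .
\end{equation}
At $k=0$, factor the positive semidefinite matrix $B_0-g_0g_0^T/\delta_0$,
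which has rank $n-1$. Multiply the factor on the right by an orthogonal matrix
so that its columns are $\ip\cdot\cdot_{x_0}$-orthogonal with nonincreasing
lengths. The lengths are positive because the columns and $g_0$ form a basis.
Set all $b_j=0$.

Consider the transition from $k$ to $k+1$. We add a temporary column
$\xi_n=z$, with $z$ from \eqref{eq:z}, and give it the labels
\[
b_n=k,\qquad \sigma_n=\sqrt{e_k},\qquad w_n=\max\{w_{n-1},1/\norm{s_k}\}.
\]
Column $n$ always \emph{expires}. Column $j<n$ expires if
\[
\sum_{t=b_j}^ke_t>\eps^{n-j}\sigma_j^2 .
\]
Let $i$ be the least index that expires, and define the \emph{cost}
\[
\rho_{k+1}=\max_{i\le l\le n}\sigma_l^2=\max\{\sigma_i^2,e_k\}.
\]
The columns $j<i$ \emph{survive}. They keep their labels and receive
corrections $\Delta_j(k+1)=\xi_j(k+1)-\xi_j(k)$. The columns $i,\dots,n-1$ are
rebuilt with birth time $k+1$, and column $n$ disappears.
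Section~\ref{sec:transition} specifies these operations and proves that they
preserve a third property.
\begin{enumerate}
\item[(F3)] If $j\le\ell<n$ and $b_\ell<t\le k$, then
\[
\norm{\Delta_j(t)}_{x_t,w_\ell}
\le\frac{\rho_t}{\sqrt\eps}\,\frac{w_j}{\sigma_jw_\ell},\qquad
|\ip{\Delta_\ell(t)}{\xi_j(t-1)}_{x_t}|
\le\frac{\rho_t}{\sqrt\eps}\,\frac{\sigma_jw_j}{\sigma_\ell w_\ell}.
\]
\end{enumerate}

The schedule alone controls the costs.

\begin{lemma}[Cost bounds]\label{lem:cost}
If column $j$ is born at time $b_j$ and survives every transition up to time
$k'$, then
\[
\max_{b_j<t\le k'}\rho_t\le\eps\sigma_j^2,\qquad
\sum_{b_j<t\le k'}\rho_t\le2\eps\sigma_j^2,\qquad
T\{f(x_{b_j})-f(x_{k'})\}\le\eps\sigma_j^2 .
\]
The sum of all costs is at most $2\eps^{1-n}\E$.
\end{lemma}

\begin{proof}
A transition with least expiring index $i$ satisfies
$\rho_{k+1}\le\eps^{i-n}\sum_{t=b_i}^ke_t$. For fixed $i$, the intervals
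$[b_i,k]$ of these transitions are disjoint. Summing over $i$ proves the last
claim. A transition survived by column $j$ has $i>j$ and
$[b_i,k]\subset[b_j,k'-1]$. The work in the latter interval is at most
$\eps^{n-j}\sigma_j^2\le\eps\sigma_j^2$. The transitions with a given $i$
therefore cost at most $\eps^{i-j}\sigma_j^2$ in total. This proves the other
claims.
\end{proof}

\subsection{Estimates during the life of a column}

A column is always orthogonal to the current step, and its total correction is
small. It therefore confines the iterates, no matter how many steps are taken.

\begin{lemma}[Confinement and near orthogonality]\label{lem:life}
Suppose that (F1)--(F3) hold up to time $k$, and let $\eps$ be sufficiently
small. Let $\ell<n$, $b=b_\ell$, and $b\le t\le k$. Let $x=x_{t'}$ with
$b\le t'\le\min\{k+1,N\}$. Then
\begin{align}
r(x_b,x)&\lesssim1/w_\ell,\label{eq:l1}\\
\norm{\xi_\ell(t)}_{x,w_\ell}&\lesssim\sigma_\ell,\label{eq:l2}\\
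|\ip{\xi_\ell(t)}{\xi_j(t)}_x|&\lesssim\sigma_\ell\sigma_jw_j/w_\ell
\qquad(j<\ell).\label{eq:l3}
\end{align}
If also $T\{f(x_b)-f(x)\}\le\eps\sigma_\ell^2$, then
\begin{equation}\label{eq:l4}
\Bigl|\sum_{j\le\ell}\beta_j\xi_j(t)/\sigma_j\Bigr|_x\gtrsim\norm\beta
\qquad(\beta\in\R^\ell).
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $\ell$. Since $b_j\le b$ for $j<\ell$, the estimates for
those columns hold at all times considered here. Let $\mathcal P$ be the set of
points $x_{t'}$ in the statement, and put
\[
w=w_\ell,\qquad \theta_j=\sigma_jw_j/w\le\sigma_j\quad(j\le\ell),\qquad
\mu_t=\frac{\rho_t}{\sqrt\eps\,\sigma_\ell^2}.
\]
Thus $\theta_\ell=\sigma_\ell$. By (F3), Lemma~\ref{lem:cost}, and
$\sigma_j\ge\sigma_\ell$, for $j\le\ell$ and $b<t\le k$,
\begin{equation}\label{eq:jumps}
\norm{\Delta_j(t)}_{x_t,w}\le\mu_t\theta_j,\qquad
|\ip{\Delta_\ell(t)}{\xi_j(t-1)}_{x_t}|\le\mu_t\sigma_\ell\theta_j,\qquad
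\sum_{b<t\le k}\mu_t\le2\sqrt\eps .
\end{equation}

\emph{Confinement.} Let $\bar r=\max_{x\in\mathcal P}r(x_b,x)$. Summation by
parts in \eqref{eq:orthogonal} gives
\[
\xi_j(b)^T(x_{t'}-x_b)=-\sum_{b<t<t'}\Delta_j(t)^T(x_{t'}-x_t).
\]
By \eqref{eq:g5} and \eqref{eq:jumps},
\begin{equation}\label{eq:abel}
|\xi_j(b)^T(x-x_b)|\lesssim\sqrt\eps\,\theta_j\bar r(1+\bar rw)
\qquad(x\in\mathcal P,\ j\le\ell).
\end{equation}
If $w_\ell=w_{\ell-1}$, then \eqref{eq:l1} follows from the induction
hypothesis and the triangle inequality, or from boundedness of $r$ when
$\ell=1$. Otherwise $\norm{\xi_\ell(b)}=\sigma_\ell w$. Apply \eqref{eq:g4} to
$\xi_\ell(b)$, with base point $x_b$ and with $x'$ attaining $\bar r$. Since
$f(x')\le f(x_b)$, we obtain
\[
\sigma_\ell w\bar r^2\lesssim
\sqrt\eps\,\sigma_\ell\bar r(1+\bar rw)+\sigma_\ell\bar r .
\]
For small $\eps$ this gives $\bar rw\lesssim1$, which is \eqref{eq:l1}.

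The norms $\norm\cdot_{x,w}$, $x\in\mathcal P$, are now uniformly equivalent by
\eqref{eq:g5}. Estimates \eqref{eq:g5}--\eqref{eq:abel} give, for $j\le\ell$
and $x,x'\in\mathcal P$,
\begin{equation}\label{eq:drift}
\norm{\xi_j(t)-\xi_j(b)}_{x,w}\lesssim\sqrt\eps\,\theta_j,\qquad
|\xi_j(t)^T(x'-x)|\lesssim\sqrt\eps\,\theta_j/w .
\end{equation}
Since $\norm{\xi_\ell(b)}_{x_b,w}\le2\sigma_\ell$, this proves \eqref{eq:l2}.
In particular, $\norm{\xi_j(t)}\lesssim\sigma_jw_j=w\theta_j$ for all
$j\le\ell$.

\emph{Near orthogonality.} Insert these bounds in \eqref{eq:g3}. For every
vector $\eta$,
\begin{equation}\label{eq:viewpoint}
|\ip\eta{\xi_j(t)}_{x'}-\ip\eta{\xi_j(t)}_x|\lesssim\theta_j\norm\eta_{x,w}
\qquad(x,x'\in\mathcal P).
\end{equation}
For $j<\ell$, let $I(t)=\ip{\xi_\ell(t)}{\xi_j(t)}_{x_b}$. Then $I(b)=0$, and
\[
I(t)-I(t-1)=\ip{\Delta_\ell(t)}{\xi_j(t-1)}_{x_b}
+\ip{\xi_\ell(t)}{\Delta_j(t)}_{x_b}.
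\]
The first term is $O(\mu_t\sigma_\ell\theta_j)$ by \eqref{eq:jumps} and
\eqref{eq:viewpoint}. The second has the same bound by the Cauchy--Schwarz
inequality. Hence $|I(t)|\lesssim\sigma_\ell\theta_j$. One more use of
\eqref{eq:viewpoint}, with $\eta=\xi_\ell(t)$, proves \eqref{eq:l3}.

\emph{Independence.} Let $\norm\beta=1$ and
$\xi=\sum_{j\le\ell}\beta_j\xi_j(b)/\sigma_j$. By Lemma~\ref{lem:cost},
estimate \eqref{eq:l4} for $\ell-1$ applies at time $b$ and at the point $x_b$.
The orthogonality in (F2) then gives $|\xi|_{x_b}\gtrsim1$. We also have
\[
\norm\xi\lesssim w,\qquad \norm\xi^2\lesssim T/\sigma_\ell^2,\qquad
|\xi^T(x_b-x)|\lesssim\sqrt\eps/w,
\]
by \eqref{eq:l2}, \eqref{eq:orthogonal}, and \eqref{eq:drift}. Put
$r=r(x,x_b)$. Apply \eqref{eq:g4} with base point $x$ and $x'=x_b$, and
multiply by $\norm\xi$. The additional hypothesis gives
\[
(r\norm\xi)^2\lesssim\sqrt\eps+r\norm\xi\,|\xi|_x+\eps .
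\]
Thus $r\norm\xi\lesssim|\xi|_x+\eps^{1/4}$, and \eqref{eq:g1} yields
$1\lesssim|\xi|_{x_b}\lesssim|\xi|_x+\eps^{1/4}$. By \eqref{eq:drift},
replacing each $\xi_j(b)$ by $\xi_j(t)$ changes $|\xi|_x$ by $O(\sqrt\eps)$.
This proves \eqref{eq:l4} for small $\eps$.
\end{proof}

\subsection{One transition}
\label{sec:transition}

To rebuild the expired columns, we first make them orthogonal to the survivors.
The next lemma shows that this moves the survivors very little. It is proved in
Appendix~\ref{app:rotation}.

\begin{lemma}[Block rotation]\label{lem:rotation}
Let $\ip\cdot\cdot$ be a positive semidefinite symmetric bilinear form with
seminorm $|\cdot|$. Let $1\le i\le n$, $\sigma_j>0$, and
$0<w_1\le\dots\le w_n$. Suppose that $\sigma_l^2\le\rho$ for $l\ge i$, that
$\rho\le\eps\sigma_j^2$ for $j<i$, and that
\[
|\ip{\xi_j}{\xi_l}|\lesssim\sigma_j\sigma_l\frac{w_j}{w_l}
\quad(1\le j,l\le n),\qquad
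\Bigl|\sum_{j<i}\beta_j\xi_j/\sigma_j\Bigr|\gtrsim\norm\beta
\quad(\beta\in\R^{i-1}).
\]
If $\eps$ is sufficiently small, there are vectors $\xi_1',\dots,\xi_n'$ with
$\sum_j\xi_j'\xi_j'^T=\sum_j\xi_j\xi_j^T$ and the following properties. For
$l\ge i$, we have $|\xi_l'|^2\lesssim\rho$. For $j<i$, the vector $\xi_j'$ is
orthogonal to $\xi_i',\dots,\xi_n'$, and
\begin{equation}\label{eq:coefficients}
\xi_j'-\xi_j=\sum_{l=1}^nc_{lj}\xi_l,\qquad
|c_{lj}|\lesssim\frac{\rho}{\sigma_j\sigma_l}\,
\frac{w_jw_l}{\max\{w_l,w_i\}^2}.
\end{equation}
\end{lemma}

Assume (F1)--(F3) up to time $k<N$. Write $x=x_{k+1}$, $\rho=\rho_{k+1}$, and
$\xi_j=\xi_j(k)$ for $j<n$. By \eqref{eq:update} and \eqref{eq:z}, $B_{k+1}$
equals $\sum_{j\le n}\xi_j\xi_j^T$ plus a nonnegative multiple of
$g_{k+1}g_{k+1}^T$.

\emph{The temporary column.} We have $r(x_k,x)\asymp\norm{s_k}$, so
\eqref{eq:l1} gives $w_n\asymp1/\norm{s_k}$. Since
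$1+\varsigma_k^2\lesssim e_k$ and $T\norm{s_k}^2\lesssim e_k$, formula
\eqref{eq:z} gives
\[
|\xi_n|_x\lesssim\sigma_n,\qquad
\norm{\xi_n}\lesssim\sigma_n+\sqrt T\lesssim\sigma_nw_n .
\]
Apply \eqref{eq:g3} with base point $x_k$ and $\eta=g_k$. Because
$\xi_j^Ts_k=0$ for $j<n$, it gives
\[
|\ip{y_k}{\xi_j}_x|=|\ip{g_k}{\xi_j}_x|\lesssim\norm{s_k}^2\sigma_jw_j .
\]
By \eqref{eq:z}, $|\ip{\xi_n}{\xi_j}_x|\lesssim\sigma_n\sigma_jw_j/w_n$.
Combining these bounds with Lemma~\ref{lem:life}, we obtain
\begin{equation}\label{eq:gram}
\norm{\xi_l}_{x,w_l}\lesssim\sigma_l,\qquad
|\ip{\xi_j}{\xi_l}_x|\lesssim\sigma_j\sigma_lw_j/w_l\qquad(1\le j,l\le n).
\end{equation}
The case $j>l$ follows by symmetry, since the weights are nondecreasing.

\emph{The survivors.} By Lemma~\ref{lem:cost}, $\rho\le\eps\sigma_j^2$ for
$j<i$, and \eqref{eq:l4} applies at $x$ with $\ell=i-1$ if $i>1$. Thus
Lemma~\ref{lem:rotation} applies to $\ip\cdot\cdot_x$. Set $\xi_j(k+1)=\xi_j'$
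for $j<i$. Let $j\le\ell<i$, so that $w_\ell\le w_i$. By
\eqref{eq:coefficients} and \eqref{eq:gram},
\begin{align}
\norm{\Delta_j(k+1)}_{x,w_\ell}
&\lesssim\sum_l|c_{lj}|\,\sigma_l\frac{\max\{w_l,w_\ell\}}{w_\ell}
\lesssim\rho\,\frac{w_j}{\sigma_jw_\ell},\label{eq:j1}\\
|\ip{\Delta_\ell(k+1)}{\xi_j}_x|
&\lesssim\sum_l|c_{l\ell}|\,\sigma_l\sigma_j\frac{w_j}{w_l}
\lesssim\rho\,\frac{\sigma_jw_j}{\sigma_\ell w_\ell}.\notag
\end{align}
The implied constants do not depend on $\eps$ or $k$. They are at most
$\eps^{-1/2}$ when $\eps$ is small, and then (F3) holds at time $k+1$.

\emph{The rebuilt columns.} Apply a further orthogonal transformation to
$\xi_i',\dots,\xi_n'$ so that they become mutually $\ip\cdot\cdot_x$-orthogonal
with nonincreasing lengths. The $n$ columns and $g_{k+1}$ span $\R^n$, so the
Gram matrix of the columns has rank exactly $n-1$. Its block of survivors is
nonsingular, by \eqref{eq:l4} and the bound
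$|\Delta_j(k+1)|_x\lesssim\eps\sigma_j$ from \eqref{eq:j1}. Hence the last
column, and no other, has length zero. It is parallel to $g_{k+1}$, and we
absorb it into the gradient term. The others define
$\xi_i(k+1),\dots,\xi_{n-1}(k+1)$.

We now have $B_{k+1}=FF^T$, where $F$ is square and its first column is a
multiple of $g_{k+1}$. The identity $F^TH_{k+1}F=I$ shows that this column is
$\pm g_{k+1}/\sqrt{\delta_{k+1}}$. This proves (F1). Define the new labels by
the formulas in (F2). The new sizes satisfy
\begin{equation}\label{eq:new-size}
\sigma_l^2\lesssim\rho_{k+1}\qquad(i\le l<n).
\end{equation}
Since $\rho_{k+1}\le\eps\sigma_j^2$ for $j<i$, the sizes remain ordered for
small $\eps$. Thus (F2) holds, and the construction is complete.

\subsection{Proof of the trace estimate}
\label{sec:trace-proof}

Fix $\eps$ small enough for the preceding arguments, and put
$\mathcal B=\tr B_0+\E$. Lemma~\ref{lem:cost} gives $\sum_t\rho_t\lesssim\E$.
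By \eqref{eq:new-size} and the initial choice of columns,
$\sigma_1^2\lesssim\mathcal B$ at all times.

Write $p_k=p(x_k)$ and $h_k=h(x_k)$. We pair each contribution to a column with
the value of $p$ at the time when that contribution was made:
\[
\kappa_j(k)=p_{b_j}^T\xi_j(b_j)+\sum_{b_j<t\le k}p_t^T\Delta_j(t),\qquad
V_k(x)=\sum_{j<n}\bigl\{\kappa_j(k)^2-(p(x)^T\xi_j(k))^2\bigr\}.
\]
For $x=x_k$, and for $x=x_{k+1}$ if $k<N$, estimates \eqref{eq:g5},
\eqref{eq:l1}, \eqref{eq:l2}, and \eqref{eq:jumps} give
\begin{equation}\label{eq:discrepancy}
|\kappa_j(k)-p(x)^T\xi_j(k)|\lesssim\sigma_j/w_j,\qquad
|p(x)^T\xi_j(k)|\lesssim\sigma_jw_j .
\end{equation}
The $j$th term of $V_k(x)$ is therefore $O(\sigma_j^2)$, and
$V_k(x_k)=O(\mathcal B)$.

We claim that
\begin{equation}\label{eq:V-jump}
V_{k+1}(x_{k+1})-V_k(x_{k+1})=O(\rho_{k+1}).
\end{equation}
The term of a rebuilt column is $O(\rho_{k+1})$ before the transition and zero
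after it. For a survivor, both $\kappa_j$ and $p_{k+1}^T\xi_j$ increase by
$p_{k+1}^T\Delta_j(k+1)$. This number is $O(\rho_{k+1}w_j/\sigma_j)$ by
\eqref{eq:j1} with $\ell=j$. By \eqref{eq:discrepancy}, the term changes by
\[
2\{\kappa_j(k)-p_{k+1}^T\xi_j(k)\}\,p_{k+1}^T\Delta_j(k+1)=O(\rho_{k+1}).
\]
This proves the claim.

By (F1) and \eqref{eq:update},
\[
p_{k+1}^TB_{k+1}p_{k+1}-p_k^TB_kp_k
=V_k(x_k)-V_k(x_{k+1})+\phi_k(u_k^Tp_{k+1})^2-\frac{h_k^2}{\delta_k}+O(1).
\]
Estimate \eqref{eq:g2} with $\xi=g_k$ gives
$g_k^Tp_{k+1}=h_k+O(\norm{s_k}^2)$. Hence
\[
\sqrt{\delta_k}\,u_k^Tp_{k+1}=h_k+\frac{h_{k+1}-h_k}{\tau_k}+O(\norm{s_k}^2).
\]
Since $h_{k+1}-h_k=O(\norm{s_k})$ and $\norm{s_k}^2/\delta_k\lesssim e_k$,
squaring gives
\begin{equation}\label{eq:up}
(u_k^Tp_{k+1})^2=\frac{h_k^2}{\delta_k}
+\frac{h_{k+1}^2-h_k^2}{\tau_k\delta_k}+O(e_k).
\end{equation}
Sum over $k<N'$, where $N'\le N$, and use \eqref{eq:V-jump}. We obtain
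\begin{equation}\label{eq:balance}
p_{N'}^TB_{N'}p_{N'}+\sum_{k<N'}(1-\phi_k)(u_k^Tp_{k+1})^2
=\sum_{k<N'}\frac{h_{k+1}^2-h_k^2}{\tau_k\delta_k}+O(\mathcal B).
\end{equation}

First take $h\equiv1$, so that $p=\nu$. Equations \eqref{eq:up} and
\eqref{eq:balance} give
\[
\nu(x_{N'})^TB_{N'}\nu(x_{N'})+\sum_{k<N'}\frac{1-\phi_k}{\delta_k}
\lesssim\mathcal B .
\]
Also $\tr(S(x_{N'})B_{N'})=\sum_j|\xi_j(N')|_{x_{N'}}^2\lesssim\mathcal B$ by
\eqref{eq:l2}. The splitting \eqref{eq:split} now gives
$\tr B_{N'}\lesssim\mathcal B$. Hence $T\lesssim\mathcal B$.

For any test function, $(u_k^Tp_{k+1})^2\lesssim1/\delta_k$. The bounds just
proved show that the left side of \eqref{eq:balance} is $O(\mathcal B)$, and so
is the sum on its right side. Apply this to $h+1$ and $h-1$, with $\Lambda+1$
in place of $\Lambda$, and use $4h=(h+1)^2-(h-1)^2$. This completes the proof
of Proposition~\ref{prop:trace}. \qed

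\section{Proof of convergence}
\label{sec:convergence}

\subsection{Progress on a regular set}

\begin{corollary}[No stalling]\label{cor:progress}
There is $\omega\in(0,1/2]$, depending only on $n,\Lambda,c_1,c_2$, with the
following property. If $x_0,\dots,x_N$ lie in a regular set and
$f(x_0)-f(x_N)\le\omega$, then $T+N\lesssim\psi(B_0)$.
\end{corollary}

\begin{proof}
By \eqref{eq:det-delta},
$\log\det B_{k+1}-\log\det B_k\ge-\log a_k\ge1-a_k$. By \eqref{eq:scales},
$\sum_{k<N}a_k\lesssim\omega T$. Therefore
\[
N\le\sum_{k<N}a_k+\log\det B_N-\log\det B_0
\lesssim\omega T+\log(1+T)+\psi(B_0).
\]
Proposition~\ref{prop:trace} bounds $T$ by a constant multiple of the same
expression. For small $\omega$, this gives $T\lesssim\psi(B_0)$, and the bound
on $N$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}(a)]
Suppose that $f(x_k)$ decreases to $f_\infty>\min f$. The set
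$K=\{f_\infty\le f\le f(x_0)\}$ is compact, and the gradient does not vanish on
it. Taylor's theorem and compactness give \eqref{eq:regular} for all pairs at
distance at most some $r_0>0$. For the other pairs, the upper bounds follow
from boundedness. The lower bound in the last line follows because
$f(x+td)-f(x)-tg(x)^Td$ is nondecreasing in $t\ge0$. Thus $K$ is regular.
Restart the count at an index where $f(x_k)-f_\infty\le\omega$.
Corollary~\ref{cor:progress} then bounds the number of remaining iterations,
which is a contradiction.
\end{proof}

\subsection{Boundedness of the matrices}
\label{sec:bounded}

We now assume the hypotheses of Theorem~\ref{thm:main}. For the rest of this
section, constants may depend on the data listed there. The iteration and the
Wolfe conditions are invariant under affine changes of variables. We may
therefore take $x_*=0$, $f(x_*)=0$, and $\nabla^2f(x_*)=I$. This changes the
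norms and $\psi$ only by bounded factors.

For $0<R^2\le f(x_0)$, let $f_R(x)=f(Rx)/R^2$. The points $x_k/R$ are Wolfe
iterates for $f_R$, with the same $B_k,a_k,\tau_k,u_k,v_k,\gamma_k$. On the
convex set $\{f_R\le1\}$, we have $\norm x\lesssim1$, the Hessian has Lipschitz
constant $O(R)$, and
\begin{equation}\label{eq:near-identity}
\nabla^2f_R=I+O(R).
\end{equation}
The shell $K_R=\{1/2\le f_R\le1\}$ is regular for $f_R$, with $\Lambda$
independent of $R$. The function
\[
h=\frac{\norm{\nabla f_R}^2-2f_R}{R},\qquad\text{with}\quad
\nabla h=\frac2R(\nabla^2f_R-I)\nabla f_R,
\]
vanishes at the origin, and its gradient is bounded and Lipschitz continuous on
$\{f_R\le1\}$, uniformly in $R$. After enlarging $\Lambda$, it is a test
function on $K_R$.

Consider a step for $f_R$ that starts in $K_R$. The relations \eqref{eq:scales}
hold even if the step leaves $K_R$, because $f_R$ is uniformly convex on
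$\{f_R\le1\}$. By \eqref{eq:near-identity},
\begin{equation}\label{eq:taylor}
\norm y^2=s^Ty+O(Rq),\qquad f_R(x_+)-f_R(x)=-q+\tfrac12s^Ty+O(Rq).
\end{equation}
Hence $\norm v^2=1+O(R)$ and $R\{h(x_+)-h(x)\}=2g^Ty+2q+O(Rq)$. Taking traces
in \eqref{eq:update} gives
\[
\tr B_+-\tr B=\frac{2g^Ty}{\tau\delta}+(1+a)\norm v^2-(1-\phi)\norm u^2 .
\]
Use $q/(\tau\delta)=a$ and the determinant formula. The result is
\begin{equation}\label{eq:psi}
\psi(B_+)-\psi(B)+\chi=R\,\frac{h(x_+)-h(x)}{\tau\delta}+O(R(1+a)),
\end{equation}
where
\[
\chi=(a-1-\log a)+\log(1+\phi\gamma)+(1-\phi)\norm u^2
\]
is a sum of three nonnegative terms.

Divide the iteration into stages. Put $k_0=0$ and $R_j^2=f(x_{k_j})$, and let
$k_{j+1}$ be the first index with $f(x_k)<(1-\omega)R_j^2$. Write
$\psi_j=\psi(B_{k_j})$. Corollary~\ref{cor:progress}, applied to $f_{R_j}$,
shows that $k_{j+1}$ is finite and that
\begin{equation}\label{eq:stage}
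k_{j+1}-k_j\lesssim\psi_j,\qquad
\tr B_k\lesssim\psi_j\quad(k_j\le k<k_{j+1}).
\end{equation}
Since $R_j\le(1-\omega)^{j/2}R_0$, the iterates converge to $x_*$.

Let $k_j<l\le k_{j+1}$, and sum \eqref{eq:psi} over $k_j\le k<l$ with $R=R_j$.
Proposition~\ref{prop:trace} and \eqref{eq:stage} bound the right sides of all
steps except the last by $O(R_j\psi_j)$ in total. The last step has the same
bound, because $h$ is bounded and $a+1/\delta\lesssim\psi_j$. Thus
\[
\psi(B_l)+\sum_{k_j\le k<l}\chi_k\le(1+CR_j)\psi_j .
\]
The sum of the $R_j$ is bounded, so
\begin{equation}\label{eq:summable}
\sup_k\psi(B_k)+\sum_{k\ge0}\chi_k\lesssim\psi(B_0).
\end{equation}
This proves Theorem~\ref{thm:main}(i).

\subsection{Rates of convergence}

By \eqref{eq:summable}, both $B_k$ and $H_k$ are bounded, and $\chi_k\to0$.
Hence $a_k\to1$, $\phi_k\gamma_k\to0$, and
$(1-\phi_k)\gamma_k\le\norm{H_k}(1-\phi_k)\norm{u_k}^2\to0$. Formula
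\eqref{eq:det-delta} gives
\begin{equation}\label{eq:ratio}
\delta_{k+1}/\delta_k=(1-\tau_k)^2+o(1).
\end{equation}
In stage $j$, the Wolfe conditions and \eqref{eq:taylor} give
$1-c_2\le\tau_k\le2(1-c_1)+O(R_j)$. Therefore
\begin{equation}\label{eq:tau}
|1-\tau_k|\le\vartheta_0+O(R_j).
\end{equation}
The ratio $\delta_k/\norm{x_k-x_*}^2$ is bounded above and away from zero. Part
(ii) follows from \eqref{eq:ratio} and \eqref{eq:tau}.

If $\alpha_k\to1$, then $\tau_k=\alpha_k/a_k\to1$, and \eqref{eq:ratio} gives
Q-superlinear convergence. For $d_k=-H_kg_k$, the identity
$s_k^Ty_k=\alpha_k^2\delta_k/a_k$ shows, for any Wolfe steps, that
$d_k^T\nabla^2f(x_*)d_k/\delta_k\to1$. Since $d_k\to0$, Taylor's theorem gives
\[
f(x_k+d_k)-f(x_k)=-\tfrac12\delta_k+o(\delta_k),\qquad
\nabla f(x_k+d_k)^Td_k=o(\delta_k).
\]
This proves (iii).

For (iv), let $\phi_k\equiv1$, and fix $\vartheta_1\in(\vartheta_0,\vartheta)$.
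Constants may now depend on $\vartheta$. For all $a>0$ and $\gamma\ge0$,
\[
\log\Bigl(\frac{\gamma}{1+\gamma}+\vartheta_1^2a\Bigr)
\le2\log\vartheta+C\chi,\qquad \chi=a-1-\log a+\log(1+\gamma).
\]
Indeed, the left side is below $2\log\vartheta$ near $(a,\gamma)=(1,0)$.
Elsewhere $\chi$ is bounded away from zero, and the left side is at most
$\log(1+a)\lesssim1+\chi$. By \eqref{eq:tau}, the inequality
$|1-\tau_k|\le\vartheta_1$ can fail only in a bounded number of stages. These
contain $O(\psi(B_0))$ steps, and each satisfies
$\log(\delta_{k+1}/\delta_k)\le C(1+\chi_k)$. Summing and using
\eqref{eq:summable}, we find
$\delta_k\le e^{C\psi(B_0)}\vartheta^{2k}\delta_0$. Finally,
$\norm{g_k}^2\le\norm{B_k}\delta_k$ and
$\delta_0\le e^{\psi(B_0)}\norm{g_0}^2$. This completes the proof of
Theorem~\ref{thm:main}. \qed

\section{Construction of a nonstationary limit for a convex quartic}
\label{sec:quartic}

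This section proves Theorem~\ref{thm:convex}(b). It is independent of
Sections~\ref{sec:overview}--\ref{sec:convergence} and has its own notation. As
in \cite{LiuEtAl2026}, a short cycle of steps drives one eigenvalue of $H_k$ to
zero. Here the objective is fixed in advance, and we steer the iteration
through the step lengths alone.

For $x=(u,v)^T$, the Hessian of \eqref{eq:quartic} is
\[
\nabla^2f(x)=
\begin{pmatrix}4\norm x^2&2v\\2v&2+2u+4\norm x^2\end{pmatrix}+8xx^T .
\]
Since $2+2u+4u^2\ge7/4$, the first matrix has determinant at least
$7\norm x^2-4v^2$. It is positive definite for $x\ne0$. The term $\norm x^4$
makes the level sets bounded.

\subsection{Planar identities and local expansions}

Consider a DFP step $s=(s_u,s_v)^T$ along a line of slope $p$, with gradient
difference $y=(y_u,y_v)^T$. Set
\[
t=\binom1p,\qquad t^\perp=\binom{-p}1,\qquad \kappa=\frac{y^Tt}{s_u},\qquad
\chi=\frac{y_v}{y^Tt},\qquad e=\binom01-\chi t,\qquad b=e^TBe .
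\]
Then $e^Ty=0$ and $e^Tt^\perp=1$, so $\Pi=I-ys^T/(s^Ty)$ equals $t^\perp e^T$.
The DFP update is $B_+=\Pi B\Pi^T+yy^T/(s^Ty)$. Therefore
\[
B_+=b\,t^\perp(t^\perp)^T+\frac{yy^T}{s^Ty},\qquad
H_+=\frac{ee^T}{b}+\frac{tt^T}{\kappa}.
\]
We have $(1,p')^T=\{1+\chi(p'-p)\}t+(p'-p)e$. Thus the next search direction
has slope $p'$ if and only if
\begin{equation}\label{eq:steer}
(p'-p)\,(b\,g_+^Tt-\kappa\chi\,g_+^Te)=\kappa\,g_+^Te .
\end{equation}
Mark the data of the next step by primes. The bound
$B_+\succeq b\,t^\perp(t^\perp)^T$ alone implies
\begin{equation}\label{eq:gain}
b'\ge b\,\{1-\chi'(p'-p)\}^2 .
\end{equation}

Let $\lambda>0$ be small. We work at points $(\lambda z,v)$ with
$1/2\le z\le2$ and $|v-\lambda|\le10\lambda^3$. With $P(z)=4z^3+4z$, uniformly
in this rectangle,
\[
f_u=\lambda^2+\lambda^3P(z)+O(\lambda^4),\qquad
f_v=1+2\lambda+2z\lambda^2+O(\lambda^3).
\]
Define $\pi_\lambda(z)=-\lambda^2+(2-P(z))\lambda^3$. A line \emph{aims at}
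$z_*$ if its slope is within $2\lambda^4$ of $\pi_\lambda(z_*)$. Along such a
line,
\begin{equation}\label{eq:line}
\nabla f^Tt=\lambda^3\{P(z)-P(z_*)\}+O(\lambda^4).
\end{equation}
Let $P[z,z']$ be the divided difference of $P$. A step from $z$ to $z'$ on such
a line, with $|z'-z|$ bounded away from zero, has
\begin{equation}\label{eq:orders}
\kappa\asymp\lambda^2,\qquad \chi=\frac{2+O(\lambda)}{\lambda P[z,z']},\qquad
g_+^Te=1+O(\lambda).
\end{equation}

\subsection{A three-step cycle}

Let $z_0=1$, $z_1=1+(1-c_2/2)\eta$, and $z_2=1+\eta$, where $0<\eta\le1/2$. A
cycle moves from $z_0$ to $z_1$, then to $z_2$, and then back to $z_0$, with
errors $O(\sqrt\lambda)$. Its three lines aim at $z_2$, $z_2$, and $z_0$.

By \eqref{eq:line}, each of these moves is in a descent direction. As
$\lambda\to0$, the ratios $\{f(x)-f(x_+)\}/|g^Ts|$ and $|g_+^Ts|/|g^Ts|$ for a
move from $z$ to $z'$ tend to
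\[
\frac{\int_z^{z'}\{P(z_*)-P(\zeta)\}\,d\zeta}{(z'-z)\{P(z_*)-P(z)\}}
\qquad\text{and}\qquad
\frac{|P(z_*)-P(z')|}{|P(z_*)-P(z)|}.
\]
As $\eta\to0$, the first quantity tends to $1/2+c_2/4$, $1/2$, and $1/2$ on the
three moves. The second tends to $c_2/2$, $0$, and $0$. We may therefore fix
$\eta$ so that all three moves satisfy the strong Wolfe conditions for small
$\lambda$. Each move decreases $f$ by $\Theta(\lambda^4)$.

Call $(x,B)$, with $B\succ0$, a \emph{$\lambda$-state} if the following
conditions hold.
\begin{enumerate}
\item[(S1)] $f(x)=\lambda+\lambda^2$ and $x=(\lambda z,v)^T$, with
$|z-z_0|\le\sqrt\lambda$ and $|v-\lambda|\le2\lambda^3$.
\item[(S2)] $B\succeq\lambda^{-6}t_0^\perp(t_0^\perp)^T$ for some
$t_0=(1,p_0)^T$ with $|p_0-\pi_\lambda(z_0)|\le\lambda^4$.
\item[(S3)] The search direction has slope $p_1$, with
$|p_1-\pi_\lambda(z_2)|\le\lambda^4$.
\end{enumerate}

\begin{lemma}[One cycle]\label{lem:cycle}
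For all sufficiently small $\lambda$, three strong Wolfe steps of DFP lead from
any $\lambda$-state to a $\lambda_+$-state with
$\lambda-\lambda_+\asymp\lambda^4$.
\end{lemma}

\begin{proof}
All slopes below are $-\lambda^2+O(\lambda^3)$, so $v$ changes by at most
$2\lambda^3$ and the steps stay in the rectangle. Put $Q=P(z_2)-P(z_0)>0$. Let
$b_1,b_2,b_3$ be the values of $b$ on the three steps.

\emph{First step.} Stop at $z=z_1$. Since $p_1-p_0=-Q\lambda^3+O(\lambda^4)$,
condition (S2), \eqref{eq:gain}, and \eqref{eq:orders} give
\[
b_1\ge\lambda^{-6}
\Bigl(1+\frac{4Q\lambda^2}{P[z_0,z_1]}+o(\lambda^2)\Bigr).
\]
At the endpoint, $|g_+^Tt|\asymp\lambda^3$. By \eqref{eq:steer}, the next slope
is $p_2=p_1+O(\lambda^5)$. The second line thus aims at $z_2$.

\emph{Second step.} Let the endpoint vary over $|z-z_2|\le\sqrt\lambda/2$. For
every such endpoint, \eqref{eq:gain} gives $b_2\ge b_1(1-O(\lambda^4))$. We
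want the next slope to be $p_3=\pi_\lambda(z_0)$, for which
$p_3-p_2=Q\lambda^3+O(\lambda^4)$. At the two ends of the interval, $g_+^Tt$
has opposite signs and magnitude of order $\lambda^{7/2}$. There the left side
of \eqref{eq:steer} has opposite signs, and its magnitude is at least a
constant times $\lambda^3\lambda^{-6}\lambda^{7/2}=\lambda^{1/2}$. The right
side is $O(\lambda^2)$. Both sides are continuous in the endpoint, so some
endpoint solves \eqref{eq:steer}. We choose it.

\emph{Third step.} The same argument gives an endpoint with
$|z-z_0|\le\sqrt\lambda/2$ after which the slope is $\pi_\lambda(z_2)$. Here
\eqref{eq:gain} gives, for every endpoint in this interval,
\[
b_3\ge b_2\Bigl(1-\frac{4Q\lambda^2}{P[z_0,z_2]}+o(\lambda^2)\Bigr).
\]

The function $P$ is strictly convex for $z>0$, so $P[z_0,z_1]<P[z_0,z_2]$.
Hence $b_3\ge\lambda^{-6}(1+c\lambda^2)$ for a fixed $c>0$. Define
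$\lambda_+>0$ by equating $\lambda_++\lambda_+^2$ with the final value of $f$.
Then $\lambda-\lambda_+\asymp\lambda^4$, and
\[
\lambda_+^{-6}=\lambda^{-6}(1+O(\lambda^3))\le b_3 .
\]
Since $\pi_{\lambda_+}-\pi_\lambda=O(\lambda^5)$, conditions (S2) and (S3) hold
with $\lambda_+$. In the rectangle, $f=v+v^2+z\lambda^3+O(\lambda^4)$. The
final point therefore has $v=\lambda_+-(1+o(1))\lambda^3$. It also has
$|u/\lambda_+-z_0|\le\sqrt\lambda/2+O(\lambda^3)$. This proves (S1).
\end{proof}

It remains to find one $\lambda$-state. Take $u=\lambda(z_0-\sqrt\lambda)$, and
choose $v=\lambda-(1+o(1))\lambda^3$ so that $f(x_0)=\lambda+\lambda^2$. Put
$p_0=\pi_\lambda(z_0)$, $p_1=\pi_\lambda(z_2)$, $t_0=(1,p_0)^T$, and
\[
B_0=\lambda^{-6}t_0^\perp(t_0^\perp)^T+\kappa_0\mathbf e_1\mathbf e_1^T,\qquad
\kappa_0=\frac{(p_1-p_0)\,g_0^Tt_0}{\lambda^6f_v(x_0)}.
\]
Both $p_1-p_0$ and $g_0^Tt_0$ are negative, so $\kappa_0>0$. The inverse is
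$H_0=\lambda^6\mathbf e_2\mathbf e_2^T+t_0t_0^T/\kappa_0$, and $H_0g_0$ has
slope $p_1$. Thus $(x_0,B_0)$ is a $\lambda$-state.

Repeated use of Lemma~\ref{lem:cycle} gives positive parameters with
$\lambda_j-\lambda_{j+1}\asymp\lambda_j^4$. They tend to zero, so the iterates
tend to the origin. This proves Theorem~\ref{thm:convex}(b). \qed

\section{Relation to known results and scope}
\label{sec:relation}

\subsection{Earlier sufficient conditions and counterexamples}

Byrd, Nocedal, and Yuan require $\sup_k\phi_k<1$ \cite{ByrdNocedalYuan1987}.
Theorem~\ref{thm:main} removes this requirement for uniformly convex objectives
with Lipschitz Hessian. It also shows that Yuan's hypothesis
$\sum_k\norm{s_k}<\infty$ \cite{Yuan1995} always holds for such objectives.
Global iteration bounds with inexact line search are known for BFGS
\cite{JinJiangMokhtari2024,Rodomanov2024}. We know of no earlier bound of this
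kind for classical DFP.

On the quartic \eqref{eq:quartic}, BFGS converges with any Wolfe steps
\cite{Powell1976}, and DFP converges with exact steps \cite{Powell1972}. The
failure thus requires both the DFP update and an inexact search. The smooth
counterexamples for BFGS in \cite{Dai2002,Mascarenhas2004,Diao2026} use
nonconvex objectives. The example of \cite{LiuEtAl2026} is uniformly convex,
requires $c_2\ge2/3$, and has a circle of accumulation points. Ours is a
polynomial, allows arbitrarily small $c_2$, and has convergent iterates. As in
\cite{LiuEtAl2026}, a linear change of variables makes $B_0=I$.

\subsection{The dependence on the initial matrix}

Powell observed that DFP with unit steps corrects a large eigenvalue of $B_0$
very slowly \cite{Powell1986}. A variant of his example shows that the term
$\psi(B_0)$ in Theorem~\ref{thm:main}(iv) has the right order as
$\tr B_0\to\infty$.

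Let $f(x)=\norm x^2/2$ on $\R^2$ and $c_1\le1/2$. Take $\beta_0>2/c_2$ and an
acute angle $\theta$ with $\sin^2\theta=2/(c_2\beta_0)$. Suppose that, in an
orthonormal basis $(t,e)$,
\[
B=I+(\beta-1)ee^T,\qquad x=G\,(e-\beta^{-1}\cot\theta\;t),\qquad G>0 .
\]
The search direction is $t'=t\cos\theta-e\sin\theta$. Put
$e'=t\sin\theta+e\cos\theta$. We can choose the step so that the new state has
the same form in the basis $(t',e')$, with
\[
\beta'-1=(\beta-1)\cos^2\theta,\qquad G'=G(1-\beta^{-1})\cos\theta,\qquad
0<1-\tau<\frac1{\beta'\sin^2\theta}.
\]
Start from $\beta=\beta_0$. For $k\le c_2\beta_0/4$, we have
$\cos^{2k}\theta\ge1/2$ and $\beta_k\ge\beta_0/2$. These steps have
$1-c_2<\tau<1$ and decrease $f$ by $(1-\tau/2)q$, so they satisfy the strong
Wolfe conditions. They leave $G_k\ge G_0/\sqrt8$, and hence
$\norm{g_k}\ge\norm{g_0}/4$.

\subsection{Scope of the results}

The constants in Theorem~\ref{thm:main} come from an induction over the columns
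of a factorization. They may grow quickly with $n$, and we have not estimated
them. The positive results hold for every implementation of a Wolfe search.
Theorem~\ref{thm:convex}(b) asserts only that some admissible choice of steps
fails. Its steps are finely tuned, and it makes no claim about a particular
line-search code.

\section{Conclusion}
\label{sec:conclusion}

For uniformly convex objectives with Lipschitz Hessian, the global convergence
question for classical DFP has a positive answer in every dimension. The weak
Wolfe conditions alone give convergence, bounded matrices, and a linear rate,
and the usual preference for the unit step gives a superlinear rate. Neither
hypothesis on the objective can be dropped. The example of \cite{LiuEtAl2026}
shows this for the Lipschitz condition, and the quartic \eqref{eq:quartic}
shows it for uniform convexity. It remains open whether the iteration bound can
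be made polynomial in the dimension and the condition number.

\appendix

\section{Proof of the block rotation lemma}
\label{app:rotation}

We describe an invariant subspace by a Riccati equation, as in Stewart
\cite{Stewart1973}, and solve the equation in weighted coordinates. If $i=1$,
take $\xi_l'=\xi_l$. Assume that $i>1$.

Let $\Gamma=(\ip{\xi_j}{\xi_l})_{j,l}$,
$\Sigma=\operatorname{diag}(\sigma_j)$, and $W=\operatorname{diag}(w_j)$. The
block indices $1$ and $2$ refer to $\{1,\dots,i-1\}$ and $\{i,\dots,n\}$. By
hypothesis, the matrix
\[
G=W\Sigma^{-1}\Gamma\Sigma^{-1}W^{-1}
\]
has bounded entries. Its block $G_{11}$ is similar to
$\Sigma_1^{-1}\Gamma_{11}\Sigma_1^{-1}$, so $\det G_{11}\gtrsim1$. Cramer's
rule gives $\norm{G_{11}^{-1}}\lesssim1$.

For a matrix $Z$, put $\widetilde Z=\Sigma_2^2Z\Sigma_1^{-2}$. Then
$\norm{\widetilde Z}\le\eps\norm Z$. For small $\eps$, the map
\[
Z\longmapsto(G_{21}+G_{22}\widetilde Z)(G_{11}+G_{12}\widetilde Z)^{-1}
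\]
is continuous on the ball $\norm{Z-G_{21}G_{11}^{-1}}\le1$ and sends it into
itself. Brouwer's theorem gives a fixed point $Z$ with $\norm Z\lesssim1$. Set
$\Phi=\Sigma_2W_2^{-1}ZW_1\Sigma_1^{-1}$. Substitution gives
\begin{equation}\label{eq:riccati}
\Gamma_{21}+\Gamma_{22}\Phi=\Phi(\Gamma_{11}+\Gamma_{12}\Phi),\qquad
|\Phi_{lj}|\lesssim\frac{\sigma_lw_j}{\sigma_jw_l}\quad(j<i\le l).
\end{equation}

Let $X=(\xi_1,\dots,\xi_{i-1})$ and $Y=(\xi_i,\dots,\xi_n)$. Define
$\xi_1',\dots,\xi_n'$ as the columns of
\[
X'=(X+Y\Phi)(I+\Phi^T\Phi)^{-1/2},\qquad
Y'=(Y-X\Phi^T)(I+\Phi\Phi^T)^{-1/2}.
\]
The matrix $(X',Y')$ equals $(X,Y)$ times an orthogonal matrix, so the sum of
the outer products is unchanged. The equation in \eqref{eq:riccati} says that
the columns of $X'$ are orthogonal to those of $Y'$. Column $l$ of $Y-X\Phi^T$
has seminorm $O(\sigma_l+\sum_j|\Phi_{lj}|\sigma_j)=O(\sqrt\rho)$. Hence
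$|\xi_l'|^2\lesssim\rho$ for $l\ge i$.

It remains to prove \eqref{eq:coefficients}. With
$E=(I+\Phi^T\Phi)^{-1/2}-I$, we have
\[
X'-X=XE+Y(\Phi+\Phi E).
\]
Also $E=\Phi^TF(\Phi\Phi^T)\Phi$, where $F(t)=\{(1+t)^{-1/2}-1\}/t$ extends
continuously to $t=0$ and satisfies $|F|\le1/2$ on $[0,\infty)$. Column $j$ of
$\Phi$ has norm $O(\sqrt\rho\,w_j/(\sigma_jw_i))$. Therefore
\[
|E_{lj}|\lesssim\frac{\rho\,w_jw_l}{\sigma_j\sigma_lw_i^2}\qquad(j,l<i),
\]
which is \eqref{eq:coefficients} for $l<i$. For $l\ge i$,
\[
|(\Phi+\Phi E)_{lj}|
\lesssim\frac{\sigma_lw_j}{\sigma_jw_l}
\Bigl(1+\sum_{j'<i}\frac{\rho\,w_{j'}^2}{\sigma_{j'}^2w_i^2}\Bigr)
\lesssim\frac{\sigma_lw_j}{\sigma_jw_l}
\le\frac{\rho\,w_j}{\sigma_j\sigma_lw_l}.
\]
This proves Lemma~\ref{lem:rotation}. \qed

\begin{thebibliography}{99}

\bibitem{BroydenDennisMore1973}
C.~G. Broyden, J.~E. Dennis, Jr., and J.~J. Mor\'e,
On the local and superlinear convergence of quasi-Newton methods,
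\emph{J. Inst. Math. Appl.} 12 (1973), 223--245.

\bibitem{ByrdNocedal1989}
R.~H. Byrd and J. Nocedal,
A tool for the analysis of quasi-Newton methods with application to
unconstrained minimization,
\emph{SIAM J. Numer. Anal.} 26 (1989), 727--739.

\bibitem{ByrdNocedalYuan1987}
R.~H. Byrd, J. Nocedal, and Y. Yuan,
Global convergence of a class of quasi-Newton methods on convex problems,
\emph{SIAM J. Numer. Anal.} 24 (1987), 1171--1190.

\bibitem{Dai2002}
Y.-H. Dai,
Convergence properties of the BFGS algorithm,
\emph{SIAM J. Optim.} 13 (2002), 693--701.

\bibitem{Davidon1991}
W.~C. Davidon,
Variable metric method for minimization,
\emph{SIAM J. Optim.} 1 (1991), 1--17.

\bibitem{Diao2026}
R. Diao,
Counterexamples for BFGS-type methods under arbitrary strong Wolfe constants,
arXiv:2609.09686, 2026.

\bibitem{Fletcher1994}
R. Fletcher,
An overview of unconstrained optimization,
in \emph{Algorithms for Continuous Optimization}, E. Spedicato, ed., Kluwer,
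1994, 109--143.

\bibitem{FletcherPowell1963}
R. Fletcher and M.~J.~D. Powell,
A rapidly convergent descent method for minimization,
\emph{Comput. J.} 6 (1963), 163--168.

\bibitem{JinJiangMokhtari2024}
Q. Jin, R. Jiang, and A. Mokhtari,
Non-asymptotic global convergence analysis of BFGS with the Armijo--Wolfe line
search, arXiv:2404.16731, 2024.

\bibitem{LiuEtAl2026}
B. Liu, Z. Wang, Z. Wen, L. Zhang, and Y. Yuan,
A counterexample to global convergence of classical DFP under the standard
strong Wolfe conditions, arXiv:2608.21708, 2026.

\bibitem{Mascarenhas2004}
W.~F. Mascarenhas,
The BFGS method with exact line searches fails for non-convex objective
functions, \emph{Math. Program.} 99 (2004), 49--61.

\bibitem{Nocedal1992}
J. Nocedal,
Theory of algorithms for unconstrained optimization,
\emph{Acta Numer.} 1 (1992), 199--242.

\bibitem{Powell1971}
M.~J.~D. Powell,
On the convergence of the variable metric algorithm,
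\emph{J. Inst. Math. Appl.} 7 (1971), 21--36.

\bibitem{Powell1972}
M.~J.~D. Powell,
Some properties of the variable metric algorithm,
in \emph{Numerical Methods for Non-linear Optimization}, F.~A. Lootsma, ed.,
Academic Press, 1972, 1--17.

\bibitem{Powell1976}
M.~J.~D. Powell,
Some global convergence properties of a variable metric algorithm for
minimization without exact line searches,
in \emph{Nonlinear Programming}, SIAM--AMS Proc. 9, 1976, 53--72.

\bibitem{Powell1986}
M.~J.~D. Powell,
How bad are the BFGS and DFP methods when the objective function is quadratic?,
\emph{Math. Program.} 34 (1986), 34--47.

\bibitem{Pu2002}
D. Pu,
Convergence of the DFP algorithm without exact line search,
\emph{J. Optim. Theory Appl.} 112 (2002), 187--211.

\bibitem{Rodomanov2024}
A. Rodomanov,
Global complexity analysis of BFGS, arXiv:2404.15051, 2024.

\bibitem{Stewart1973}
G.~W. Stewart,
Error and perturbation bounds for subspaces associated with certain eigenvalue
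problems, \emph{SIAM Rev.} 15 (1973), 727--764.

\bibitem{Xu1997}
D. Xu,
Global convergence analysis of the DFP algorithm (in Chinese),
\emph{Math. Numer. Sin.} 19 (1997).

\bibitem{Yuan1995}
Y. Yuan,
Convergence of DFP algorithm,
\emph{Sci. China Ser. A} 38 (1995), 1281--1294.

\end{thebibliography}

\end{document}
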